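\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tGL}{\widetilde{\mathrm{GL}}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}

\begin{document}
\title[Dirac cohomology of irreducible Harish-Chandra modules]{Dirac cohomology of irreducible Harish-Chandra modules and Dirac series of $\widetilde{\mathrm{GL}}(n,\mathbb{R})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
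We determine the Dirac cohomology of every irreducible Harish-Chandra module, unitary or not, of a connected real reductive group. For a linear group it is obtained from the character formula by keeping the tempered terms and deleting their signs. In particular, the criterion of Ding and Zhang for non-zero Dirac cohomology of $\GL(n,\bH)$, expressed through the infinitesimal character, holds without unitarity. We also classify the genuine Dirac series of the double cover of $\GL(n,\bR)$ and prove their conjecture that the spin lowest $K$-type is unique and has multiplicity one.
\end{abstract}

\subjclass[2020]{Primary 22E46.}
\keywords{Dirac cohomology, Kazhdan--Lusztig--Vogan polynomial, spin lowest $K$-type.}
\maketitle

\section{Introduction}

The Dirac operator entered representation theory through Parthasarathy's work on the discrete series \cite{Pa}. Vogan later used it to attach to a Harish-Chandra module $X$ a finite-dimensional $\widetilde K$-module $H_D(X)$, its Dirac cohomology. Huang and Pand\v zi\'c \cite{HP1} proved that any $\widetilde K$-type of $H_D(X)$ determines the infinitesimal character of $X$. This leaves finitely many candidates for the constituents of $H_D(X)$, but it does not give their multiplicities. Finding them is recorded as a problem in \cite{BPT}, already for unitary $X$. The irreducible unitary modules with $H_D(X)\ne0$ form the Dirac series, and their Dirac cohomology comes from their spin lowest $K$-types \cite{Do}.

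The earlier results closest to ours are the following.
\begin{itemize}
\item[(i)] Unitary modules. The Dirac series has been classified group by group, for instance for complex classical groups \cite{BDW}, $\GL(n,\bR)$ \cite{DW}, $\GL(n,\bH)$ \cite{DZ}, $\mathrm U(n,2)$ \cite{WDZZ} and several exceptional groups \cite{DDY}.
\item[(ii)] General modules. The Dirac cohomology is known for finite-dimensional modules \cite{HKP} and, relative to a Levi subalgebra, for simple highest weight modules \cite{HX}. Its Euler characteristics, the ordinary and the twisted Dirac index, are computed in \cite{BPT}. In equal rank and at regular infinitesimal character, Huang \cite{H2} showed that the index detects the Dirac cohomology. At singular infinitesimal character this fails \cite{DDY}.
\end{itemize}

Our starting point is the main theorem of Ding and Zhang \cite{DZ}. It says that an irreducible \emph{unitary} module of $\GL(n,\bH)$ has non-zero Dirac cohomology whenever \cite{HP1} allows its infinitesimal character, and that it then has a unique spin lowest $K$-type, of multiplicity one. They prove the last property for $\GL(n,\bR)$ as well, and conjecture it for the cover $\tGL(n,\bR)$.

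In this paper we first compute $H_D(X)$ with no assumption on unitarity, on the rank or on the infinitesimal character, for every connected group in the Harish-Chandra class (Theorem \ref{main}). For a linear group the answer is as follows. Write $X=\sum_\delta M(\delta,X)I(\delta)$ in terms of standard modules. Then
\begin{equation}\label{formula}
H_D(X)\cong\bigoplus_{\delta\ \mathrm{tempered}}|M(\delta,X)|\,H_D(\delta).
\end{equation}
The modules $H_D(\delta)$ are explicit, and the Kazhdan--Lusztig--Vogan algorithm computes $M(\delta,X)$. In equal rank and at regular infinitesimal character, \eqref{formula} should be credited to \cite{H2}. For a nonlinear group, $|M(\delta,X)|$ is replaced by a total multiplicity in local cohomology.

For $\GL(n,\bH)$ we deduce that \emph{every} irreducible module with an allowed infinitesimal character has non-zero Dirac cohomology (Corollary \ref{quat}). For complex groups the multiplicity is the value at $1$ of a Kazhdan--Lusztig polynomial (Corollary \ref{complex}).

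We then turn to $\tGL(n,\bR)$. Using Huang's unitary dual \cite{H1}, we list its genuine Dirac series and prove the conjecture of \cite{DZ} (Theorem \ref{cover}). The tool is an exact formula for the Dirac cohomology of unitarily induced modules (Proposition \ref{induction}).

To prove \eqref{formula} we extend Dirac cohomology to the equivariant derived category and show that it depends only on local cohomology along one closed subvariety of the flag variety. Several ideas are borrowed. The correction terms in \eqref{bigD} are those of the noncommutative Cartan differential of Alekseev and Meinrenken \cite{AM}. The comparison with nilpotent Lie algebra homology comes from \cite{HPR,HX,H2}. Deducing purity from a contracting action is a standard method, used for $K$-orbits in \cite{BB3}. Proposition \ref{induction} rests on an inequality from Kostant's theory of multiplets \cite{Ko}; related computations appear in \cite{BP} for complex groups and in \cite{CHS} for tempered representations.

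It would be interesting to know whether \eqref{formula} holds verbatim for nonlinear groups. Only the parity statement in Theorem \ref{linear}(b) and the comparison in Theorem \ref{linear}(a) would have to be extended.

\section{Preliminaries}

\subsection{Dirac cohomology}
Unless stated otherwise, $G$ is a connected real reductive group in the Harish-Chandra class, possibly nonlinear. Let $\theta$ be a Cartan involution, $K=G^\theta$, and $\mf g=\mf k\oplus\mf p$ the complexified Cartan decomposition. Let $T\subset K$ be a maximal torus and $\mf h=\mf t\oplus\mf a$ the fundamental Cartan subalgebra. Put $l_0=\dim\mf a$, and extend functionals on $\mf t$ by zero on $\mf a$. Fix an invariant form, positive on $\mf p_0$ and negative on $\mf k_0$. Fix $\Delta^+(\mf k,\mf t)$, with half sum $\rho_c$. We write $E_\gamma$ for the irreducible $\mf k$-module of highest weight $\gamma$, and $\{\mu\}$ for the dominant $W(\mf k,\mf t)$-conjugate of $\mu$.

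Let $S_G$ be a spin module for $C(\mf p)$ and $\widetilde K$ the spin cover of $K$. As a $\mf k$-module, $S_G$ is self-dual and
\begin{equation}\label{spin}
S_G\cong2^{[l_0/2]}\bigoplus_jE_{\rho_n^{(j)}}.
\end{equation}
Here $\rho_n^{(j)}+\rho_c$ runs over the half sums of the $\theta$-stable positive systems of $\Delta(\mf g,\mf h)$ compatible with $\Delta^+(\mf k,\mf t)$. Call a dominant weight $\gamma$ \emph{relevant} if $\gamma-\rho_n^{(j)}$ is a weight of $T$. Only relevant $\gamma$ can occur in $X\otimes S_G$ for a $(\mf g,K)$-module $X$.

The Dirac operator is $D=\sum Z_i\otimes Z_i\in U(\mf g)\otimes C(\mf p)$, for an orthonormal basis $Z_i$ of $\mf p_0$. It commutes with the diagonal copy $\mf k_\Delta$ of $\mf k$. In terms of Casimir elements,
\begin{equation}\label{square}
D^2=-(\Omega_{\mf g}+\|\rho\|^2)+(\Omega_{\mf k_\Delta}+\|\rho_c\|^2).
\end{equation}
One sets $H_D(X)=\ker D/(\ker D\cap\operatorname{im}D)$, computed on $X\otimes S_G$. See \cite{HP2} for these facts.

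\begin{theorem}[\cite{HP1}]\label{HP}
If $X$ has an infinitesimal character and $E_\gamma$ occurs in $H_D(X)$, then that infinitesimal character is $\gamma+\rho_c$.
\end{theorem}

\subsection{Spin lowest $K$-types}
The spin norm of $E_\tau$ is $\min_j\|\{\tau-\rho_n^{(j)}\}+\rho_c\|$. The $K$-types of a module that minimize it are its spin lowest $K$-types \cite{Do}.

Let $\pi$ be unitary of finite length, with real infinitesimal character $\Lambda$. The Dirac inequality says that $\|\gamma+\rho_c\|\ge\|\Lambda\|$ for all $E_\gamma\subset\pi\otimes S_G$. Moreover $H_D(\pi)=\ker D^2$ is the sum of the isotypic components for which equality holds. Let $e(\pi)$ be the length of the $\mf k$-module $H_D(\pi)$ divided by $2^{[l_0/2]}$. The PRV component of a tensor product occurs once and is the only component minimizing $\|\gamma+\rho_c\|$. Hence \eqref{spin} gives
\begin{equation}\label{e}
e(\pi)=\sum_\tau[\pi:E_\tau]\cdot\#\big\{j:\|\{\tau-\rho_n^{(j)}\}+\rho_c\|=\|\Lambda\|\big\}.
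\end{equation}
In particular, if $e(\pi)=1$, then $\pi$ has a unique spin lowest $K$-type, of multiplicity one.

\subsection{Localization and standard modules}
Let $\mc B$ be the flag variety of $\mf g$. For $x\in\mc B$, let $\mf b_x$ be the Borel subalgebra, $\mf n_x$ its nilradical and $\rho_x$ the half sum of the roots in $\mf n_x$. A real infinitesimal character $\Lambda$ has a unique representative $\lambda_x\in(\mf b_x/\mf n_x)^*$ which is dominant for the roots in $\mf g/\mf b_x$. Let $\mc D_\Lambda$ be the sheaf of differential operators twisted by $\lambda_x+\rho_x$, and let $U_\Lambda$ be the quotient of $U(\mf g)$ with infinitesimal character $\Lambda$.

For a $K_\bC$-orbit $Q$, the inclusion $j_Q:Q\to\mc B$ is affine. An irreducible equivariant twisted connection $\tau$ on $Q$ gives a standard sheaf $\mc I(Q,\tau)=j_{Q*}\tau$. Every irreducible $(\mc D_\Lambda,K_\bC)$-module with support $\overline Q$ embeds in such a sheaf \cite{HMSW}.

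\begin{theorem}[\cite{BB1,BB2}; see also {\cite[Chapter 3]{Mi}}]\label{BB}\
\begin{itemize}
\item[(a)] The functor $\Gamma=\Gamma(\mc B,\cdot)$ is exact on quasi-coherent $\mc D_\Lambda$-modules. It gives a bijection from the irreducible $(\mc D_\Lambda,K_\bC)$-modules with non-zero sections to the irreducible $(U_\Lambda,K)$-modules.
\item[(b)] Suppose $\Lambda$ is regular, and let $w$ be in the Weyl group. The part of $H_*(\mf n_x,\Gamma\mc F)$ of weight $w\lambda_x+\rho_x$ is the derived fibre at $x$ of $LI_w\mc F$. Here $LI_w$ is the intertwining functor, defined by twisted pull-back and push-forward along the variety of pairs in relative position $w$.
\end{itemize}
\end{theorem}

Now let $G$ be linear. For an irreducible module $\delta$, let $I(\delta)$ be the standard module with Langlands submodule $\delta$. Thus $I(\delta)=\delta$ when $\delta$ is tempered. The $I(\delta)$ form a basis of the Grothendieck group, and $M(\delta,X)$ denotes the coefficient of $I(\delta)$ in $X$. We write $\mc H^k_Z$ for the local cohomology sheaves along a closed subvariety $Z$.

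\begin{theorem}\label{linear}
Let $G$ be linear.
\begin{itemize}
\item[(a)] \textup{(\cite{HMSW}, \cite[Chapter XI]{KV})} The module $\Gamma\mc I(Q,\tau)$ is zero or a finite direct sum of standard modules. These are tempered if, for $x\in Q$, the weight $\lambda_x$ vanishes on the split part of a $\theta$-stable Cartan subalgebra of $\mf b_x$.
\item[(b)] \textup{(\cite{LV,V}; for non-integral $\Lambda$ see \cite[Chapters 16, 17]{ABV})} If $\mc M$ is an irreducible $(\mc D_\Lambda,K_\bC)$-module and $Q$ is a closed orbit, then all $k$ with $\mc H^k_Q(\mc M)\ne0$ have the same parity.
\end{itemize}
\end{theorem}

\subsection{Equivariant complexes}
An \emph{equivariant complex} of $U_\Lambda$-modules is a bounded complex $(V,d)$ with an algebraic action $\nu$ of $K_\bC$ and a $K_\bC$-equivariant action $\pi$ of $U_\Lambda$, both commuting with $d$. It is also equipped with $U_\Lambda$-linear operators $\iota_\xi$ of degree $-1$, depending linearly and equivariantly on $\xi\in\mf k$, such that
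\[
\iota_\xi\iota_\eta+\iota_\eta\iota_\xi=0,\qquad d\iota_\xi+\iota_\xi d=\omega_\xi:=\nu(\xi)-\pi(\xi).
\]
An equivariant complex concentrated in degree zero is just a $(U_\Lambda,K)$-module.

The same definition applies to quasi-coherent $\mc D_\Lambda$-modules. Let $\mathbf D_\Lambda$ be the homotopy category of such complexes with coherent cohomology, localized at the quasi-isomorphisms.

\begin{theorem}[Beilinson; Bernstein--Lunts \cite{BL2}]\label{BL}
The category $\mathbf D_\Lambda$ is equivalent to the geometric bounded equivariant derived category of coherent $\mc D_\Lambda$-modules, defined by free resolutions of the $K_\bC$-space $\mc B$ as in \cite{BL1}. The equivalence is triangulated and is the identity on $(\mc D_\Lambda,K_\bC)$-modules.
\end{theorem}

\subsection{The genuine unitary dual of $\tGL(n,\bR)$}\label{dual}
For $n\ge2$, let $\tGL(n,\bR)$ be the double cover of $\GL(n,\bR)$ with maximal compact subgroup $\mathrm{Pin}(n)$. It is the universal cover when $n\ge3$. Let $G_n$ be its identity component, with maximal compact subgroup $\mathrm{Spin}(n)$. Genuine $K$-types have all coordinates in $\frac12+\bZ$.

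Put $m=[n/2]$, and let a bar denote the change of sign of the last coordinate. If $n=2m$, then $\rho_c=(m-1,\dots,0)$, and the $\rho_n^{(j)}$ are $\rho_n=(m,\dots,1)$ and $\overline{\rho_n}$. If $n=2m+1$, then $\rho_c=(m-\frac12,\dots,\frac12)$, and the only $\rho_n^{(j)}$ is $(m+\frac12,\dots,\frac32)$. As an infinitesimal character, $(a_1,\dots,a_m)\in\mf t^*$ has the standard coordinates $\pm a_i/2$, together with one $0$ if $n$ is odd.

For $c\in\{\frac12,\frac32,\dots\}$, let $\sigma(k,c)$ be the $A_{\mf q}(\lambda)$ module of $G_{2k}$ with Levi subalgebra $\mf{gl}(k,\bC)$ and lowest $K$-type $(c,\dots,c)$. Its infinitesimal character is the chain
\[
\mc A(k,c)=(c+k-2,\ c+k-4,\ \dots,\ c-k),
\]
whose entries may be negative. No root of the nilradical of $\mf q$ is integral, so the usual vanishing and irreducibility theorems apply. The noncompact part of this nilradical is $\mathrm{Sym}^2\bC^k$. By Blattner's formula, the $K$-types of $\sigma(k,c)$ are therefore
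\begin{equation}\label{ktypes}
(c+2\mu_k,\dots,c+2\mu_1),\qquad 0\le\mu_1\le\dots\le\mu_k,\quad\mu_j\in\bZ,
\end{equation}
each with multiplicity one.

Inducing $\sigma(k,c)$ to $\tGL(2k,\bR)$ gives the genuine Speh representations when $c\ge\frac32$. When $c=\frac12$ it gives $T_{2k}$, where $T_n$ denotes an irreducible representation with infinitesimal character $\rho/2$ containing a pin representation of $K$; compare \cite{Lu}. All of these are unitary.

\begin{theorem}[\cite{H1}; see also \cite{AH}]\label{Huang}
The genuine irreducible unitary representations of $\tGL(n,\bR)$ are the representations unitarily induced from genuine irreducible representations of Levi subgroups whose factors, up to unitary twists, are of the following kinds:
\begin{itemize}
\item[(i)] representations $T_k$ and genuine Speh representations;
\item[(ii)] complementary series $\Ind(\sigma|\det|^s\otimes\sigma|\det|^{-s})$, with $\sigma$ as in \textup{(i)} and $s$ in an open interval $(0,s_\sigma)$.
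\end{itemize}
\end{theorem}

The blocks of a Levi subgroup need not commute in the cover. We use the word ``factors'' only through the restriction to the identity component, which is a sum of ordinary tensor products.

\section{Dirac cohomology of irreducible modules}

\subsection{The subvariety attached to a $\widetilde K$-type}\label{setup}
Fix a relevant $\gamma$ and put $\Lambda=\gamma+\rho_c$. Let $\mf q=\mf l+\mf u$ be the $\theta$-stable parabolic subalgebra whose roots are those with $\langle\Lambda,\alpha\rangle\ge0$. Let $\bar{\mf q}=\mf l+\bar{\mf u}$ be its opposite.

Since $\Lambda$ is regular for $\mf k$, we have $\mf l\cap\mf k=\mf t$. So all roots of $\mf l$ are noncompact imaginary. A root that is a sum of two such roots would be compact. Hence the roots of $\mf l$ are $\pm\beta_1,\dots,\pm\beta_r$ with the $\beta_i$ strongly orthogonal, and $[\mf l,\mf l]\cong\mf{sl}_2^{\,r}$. Put
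\[
F=\{x\in\mc B:\mf b_x\subset\bar{\mf q}\}\cong(\mathbb P^1)^r,\qquad Z=K_\bC\cdot F\cong K_\bC\times_{\bar B_K}F,
\]
where $\bar B_K$ is the Borel subgroup of $K_\bC$ with Lie algebra $\bar{\mf q}\cap\mf k$. The variety $Z$ is smooth and closed, being the preimage of the closed orbit of $\bar{\mf q}$ in a partial flag variety.

For $\varepsilon\in\{\pm1\}^r$, let $\mf b_\varepsilon\subset\mf q$ be the Borel subalgebra containing $\mf h$ and the root spaces of the $\varepsilon_i\beta_i$. Let $\rho_\varepsilon$ be its half sum of roots. The orbits $Q_\varepsilon=K_\bC\cdot\bar{\mf b}_\varepsilon$ are the $2^r$ closed orbits in $Z$. Since $\gamma$ is relevant, each $Q_\varepsilon$ supports exactly one irreducible $(\mc D_\Lambda,K_\bC)$-module $\mc N_\varepsilon$. By \cite{HMSW,KV},
\[
\delta_\varepsilon:=\Gamma\mc N_\varepsilon\cong A_{\mf b_\varepsilon}(\Lambda-\rho_\varepsilon).
\]
This is a fundamental series representation or a limit of such. It is irreducible and tempered, with lowest $K$-type $\gamma+(\rho_\varepsilon-\rho_c)$.

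\subsection{The multiplicity formula}
By Theorem \ref{HP}, $E_\gamma$ can occur in $H_D(X)$ only when $X$ has infinitesimal character $\Lambda$. So the following theorem determines $H_D(X)$ for all irreducible $X$.

\begin{theorem}\label{main}
Let $X$ be an irreducible $(\mf g,K)$-module with infinitesimal character $\Lambda=\gamma+\rho_c$. Let $\mc M$ be the irreducible $(\mc D_\Lambda,K_\bC)$-module with $\Gamma\mc M=X$.
\begin{itemize}
\item[(i)] We have
\[
[H_D(X):E_\gamma]=2^{[l_0/2]}\sum_{\varepsilon\in\{\pm1\}^r}\ \sum_{k\ge0}\ [\mc H^k_Z(\mc M):\mc N_\varepsilon].
\]
\item[(ii)] If $G$ is linear, then
\[
[H_D(X):E_\gamma]=2^{[l_0/2]}\sum_{\varepsilon\in\{\pm1\}^r}|M(\delta_\varepsilon,X)|.
\]
Consequently \eqref{formula} holds for every irreducible $(\mf g,K)$-module.
\end{itemize}
\end{theorem}

\begin{proof}
We use four results proved in Section \ref{proofs}. Proposition \ref{functor} gives an additive functor $\Phi$ from $\mathbf D_\Lambda$ to vector spaces. It is invariant under shifts, takes distinguished triangles to long exact sequences, and sends a module $\mc F$ to $\Hom_{\mf k}(E_\gamma,H_D(\Gamma\mc F))$.

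For (i): Let $i$ and $j$ be the inclusions of $Z$ and of its complement, and consider the triangle
\begin{equation}\label{triangle}
i_*i^!\mc M\longrightarrow\mc M\longrightarrow j_*j^*\mc M\xrightarrow{+1}.
\end{equation}
Filter the complement of $Z$ by orbits. This writes $j_*j^*\mc M$ as an iterated extension of shifts of standard sheaves $\mc I(Q,\tau)$ with $Q\cap Z=\emptyset$. By Lemma \ref{off}, $\Phi$ vanishes on all of them. By Lemma \ref{pure},
\begin{equation}\label{split}
i_*i^!\mc M\cong\bigoplus_k\mc H^k_Z(\mc M)[-k],\qquad\text{with each }\mc H^k_Z(\mc M)\text{ semisimple}.
\end{equation}
Therefore $\Phi(\mc M)\cong\bigoplus_k\Phi(\mc H^k_Z(\mc M))$. By Lemma \ref{on}, each summand $\mc N_\varepsilon$ contributes $2^{[l_0/2]}$, and the other irreducible summands contribute nothing.

For (ii): We apply the additive function $M(\delta_\varepsilon,\Gamma(\cdot))$ to \eqref{triangle}. If $Q\cap Z=\emptyset$, then $\Gamma\mc I(Q,\tau)$ is a direct sum of standard modules by Theorem \ref{linear}(a). None of them is $\delta_\varepsilon$, by Lemmas \ref{off} and \ref{on}. So the third term of \eqref{triangle} contributes zero.

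If $Q\subset Z$, choose $x\in Q\cap F$ and a $\theta$-stable Cartan subalgebra in $\mf b_x\cap\mf l$. Then $\lambda_x$ is the restriction of $\Lambda$, viewed as a character of $\mf l$, and this character vanishes on $\mf l\cap\mf p$. By Theorem \ref{linear}(a), the sections of an irreducible $\mc N$ supported in $Z$ are thus zero or irreducible tempered. So $M(\delta_\varepsilon,\Gamma\mc N)$ is $1$ for $\mc N=\mc N_\varepsilon$ and $0$ otherwise. We obtain
\[
M(\delta_\varepsilon,X)=\sum_k(-1)^k[\mc H^k_Z(\mc M):\mc N_\varepsilon].
\]
Suppose $\mc N_\varepsilon$ occurs in $\mc H_Z^k(\mc M)$. Taking local cohomology of \eqref{split} along $Q_\varepsilon$ shows that $\mc H^k_{Q_\varepsilon}(\mc M)\neq0$. By Theorem \ref{linear}(b), all non-zero terms of the sum have the same sign. So the multiplicity formula in (ii) follows from (i).

Applied to a tempered $\delta$, it shows that $[H_D(\delta):E_\gamma]$ is $2^{[l_0/2]}$ if $\delta$ is one of the $\delta_\varepsilon$, and is zero otherwise. Letting $\gamma$ vary gives \eqref{formula}.
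\end{proof}

\begin{remark}
An irreducible module of a disconnected group restricts to a finite direct sum of irreducible modules of the identity component. So Theorem \ref{main} determines its Dirac cohomology as a $\mf k$-module. This covers $\GL(n,\bR)$ and $\tGL(n,\bR)$. For these groups $r=0$, unless $n$ is even and the last coordinate of $\Lambda$ is zero, in which case $r=1$.
\end{remark}

\subsection{The $\GL(n,\bH)$ case and the complex case}
For $G=\GL(n,\bH)$ we have $K=\mathrm{Sp}(n)$, $l_0=n$ and $\rho_c=(n,\dots,1)$. The weights $\gamma+\rho_c$ are
\begin{equation}\label{allowed}
\Lambda=(a_1,\dots,a_n),\qquad a_1>\dots>a_n>0,\quad a_i\in\bZ.
\end{equation}
Their standard coordinates are $\pm a_i/2$, so $r=0$.

Let $n_0$ and $n_1$ be the numbers of even and of odd $a_i$. Standard modules are induced from $(\bH^\times)^n$, and the two coordinates belonging to one factor $\bH^\times$ differ by an integer. Hence a Langlands parameter with infinitesimal character $\Lambda$ splits into an even and an odd part. No root joining the two parts is integral, so parabolic induction from $\GL(n_0,\bH)\times\GL(n_1,\bH)$ preserves irreducibility \cite{SV}. Thus every irreducible $X$ with infinitesimal character $\Lambda$ is induced from a module $X_0\boxtimes X_1$, where $X_j$ is irreducible with regular integral infinitesimal character.

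The Cartan subgroups of $\GL(n_j,\bH)$ are connected. So $X_j$ corresponds to the intersection complex, with constant coefficients, of the closure of an $\mathrm{Sp}(2n_j,\bC)$-orbit in the flag variety. There is only one closed orbit, and it lies in every orbit closure. Let $p(X_j)\ge1$ be the total dimension of the stalk of this complex at a point of the closed orbit. Put $p(X_j)=1$ if $n_j=0$.

\begin{corollary}\label{quat}
An irreducible Harish-Chandra module $X$ of $\GL(n,\bH)$ has non-zero Dirac cohomology if and only if its infinitesimal character is of the form \eqref{allowed}. In that case
\[
H_D(X)\cong2^{[n/2]}\,p(X_0)\,p(X_1)\,E_{\Lambda-\rho_c}.
\]
\end{corollary}

\begin{proof}
Necessity is Theorem \ref{HP}. The tempered module $\delta$ of Subsection \ref{setup} is induced from the corresponding tempered module $\delta_0\boxtimes\delta_1$. Induction takes standard modules to standard modules in the Grothendieck group, so $M(\delta,X)=M(\delta_0,X_0)M(\delta_1,X_1)$. Comparing the two parts of Theorem \ref{main} for $X_j$, and using the self-duality of the intersection complex, gives $|M(\delta_j,X_j)|=p(X_j)$. Now apply Theorem \ref{main}(ii) to $X$.
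\end{proof}

In these terms, the multiplicity-one theorem of \cite{DZ} says that $p(X_0)=p(X_1)=1$ when $X$ is unitary.

Next let $G$ be a connected complex reductive group of rank $l$, with Weyl group $W$. As in \cite{BP}, let $J(\lambda_L,\lambda_R)$ be the Langlands subquotient of the principal series with $T$-weight $\lambda_L-\lambda_R$ and $A$-weight $\lambda_L+\lambda_R$. By Theorem \ref{HP}, only the modules $J(\lambda,-w\lambda)$, with $w\in W$ and $2\lambda$ a dominant regular weight of $T$, can have Dirac cohomology. Let $W_\lambda$ be the integral Weyl group, consisting of the $w$ for which $w\lambda-\lambda$ lies in the root lattice. Let $P_{y,w}$ be its Kazhdan--Lusztig polynomials.

\begin{corollary}\label{complex}
The module $J(\lambda,-w\lambda)$ has non-zero Dirac cohomology if and only if $w\in W_\lambda$. In that case
\[
H_D\big(J(\lambda,-w\lambda)\big)\cong2^{[l/2]}\,P_{e,w}(1)\,E_{2\lambda-\rho_c}.
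\]
\end{corollary}

\begin{proof}
Here $r=0$ and $\delta=J(\lambda,-\lambda)$. If $w\notin W_\lambda$, the centre of $G$ acts differently on $\delta$ and on $J(\lambda,-w\lambda)$, so the coefficient of $\delta$ is zero. If $w\in W_\lambda$, the Bernstein--Gelfand equivalence \cite{BG} and the Kazhdan--Lusztig character formula show that the coefficient is $\pm P_{e,w}(1)\neq0$.
\end{proof}

For example, take $\GL(4,\bC)$, $\lambda=\rho_c$ and $w=3412$. Then $P_{e,w}=1+q$, so multiplicity one fails without unitarity.

\subsection{The Dirac series of $\tGL(n,\bR)$ and their spin lowest $K$-types}
Choose pairs $(k_1,c_1),\dots,(k_t,c_t)$ as in Subsection \ref{dual}, with $\sum k_i=m=[n/2]$. Let $L\subset\tGL(n,\bR)$ be the Levi subgroup with blocks of sizes $2k_1,\dots,2k_t$, and one further block of size $1$ if $n$ is odd. The tensor product $\boxtimes_i\,\sigma(k_i,c_i)$, taken trivial on the further block, is a representation of the identity component of $L$. We say that $\pi$ is \emph{attached to the chains} $\mc A(k_i,c_i)$ if it is unitarily induced from an irreducible representation of $L$ containing this tensor product.

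\begin{theorem}\label{cover}
A genuine irreducible unitary representation $\pi$ of $\tGL(n,\bR)$ has non-zero Dirac cohomology if and only if it is attached to chains whose $m$ entries have pairwise distinct absolute values.

In that case $\pi$ has a unique spin lowest $\mathrm{Pin}(n)$-type, and it occurs with multiplicity one. If $\Lambda$ lists the absolute values in decreasing order, then as $\mf k$-modules
\[
H_D(\pi)\cong\begin{cases}2^{[m/2]}\big(E_{\Lambda-\rho_c}\oplus E_{\overline\Lambda-\rho_c}\big),&n=2m,\\[2pt]
2^{[(m+1)/2]}E_{\Lambda-\rho_c},&n=2m+1.\end{cases}
\]
\end{theorem}

The proof is given in Section \ref{unique}. Representations that are not genuine factor through $\GL(n,\bR)$ and are treated in \cite{DZ}. Hence the conjecture stated in the introduction of \cite{DZ} is true.

\begin{example}
There are four genuine Dirac series of $\tGL(4,\bR)$ with infinitesimal character $\rho/2=(\frac32,\frac12)$:
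\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{lcc}\hline
\text{Chains}&\text{Lowest $K$-type}&\text{Spin lowest $K$-type}\\\hline
(\frac12,-\frac32)&(\frac12,\frac12)&(\frac52,\frac12)\\
(\frac32,-\frac12)&(\frac32,\frac32)&(\frac32,\frac32)\\
(\frac32)\cup(-\frac12)&(\frac52,\frac12)&(\frac52,\frac12)\\
(\frac32)\cup(\frac12)&(\frac52,\frac32)&(\frac52,\frac32)\\\hline
\end{array}
\]
\end{example}

\section{Dirac cohomology on the equivariant derived category}\label{proofs}

We keep the notation of Subsection \ref{setup} and prove the four results used for Theorem \ref{main}. The following elementary fact is needed twice.

\begin{lemma}\label{top}
Let $C$ be a vector space with a finite grading. Let $\partial=\partial_1+\partial_0+\partial_{-1}+\cdots$ be an operator with $\partial^2=0$, where $\partial_k$ has degree $k$. If $\ker\partial_1=\operatorname{im}\partial_1$, then $\ker\partial=\operatorname{im}\partial$.
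\end{lemma}

\begin{proof}
If $\partial v=0$, the top component of $v$ is killed by $\partial_1$, so it equals $\partial_1u$ for a homogeneous $u$. Then $v-\partial u$ is a cycle of smaller top degree, and we repeat.
\end{proof}

\subsection{The Dirac operator of an equivariant complex}

\begin{proposition}\label{functor}
There is an additive functor $\Phi$ from $\mathbf D_\Lambda$ to vector spaces with the following properties.
\begin{itemize}
\item[(i)] For a $(\mc D_\Lambda,K_\bC)$-module $\mc F$, we have $\Phi(\mc F)=\Hom_{\mf k}(E_\gamma,H_D(\Gamma\mc F))$.
\item[(ii)] We have $\Phi\circ[1]\cong\Phi$, and $\Phi$ takes distinguished triangles to long exact sequences.
\end{itemize}
\end{proposition}

\begin{proof}
The functor $\Gamma$ is exact, so it takes equivariant complexes to equivariant complexes and preserves quasi-isomorphisms and cones. It therefore suffices to construct $\Phi(V)$ for an equivariant complex $V$ of $U_\Lambda$-modules.

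\textbf{Step 1: the operator.} Let $\xi_a$ be an orthonormal basis of the complex Lie algebra $\mf k$. Write $[\xi_a,\xi_b]=f_{abc}\xi_c$, summing over repeated indices. The $f_{abc}$ are totally antisymmetric. Put $\iota_a=\iota_{\xi_a}$ and $\omega_a=\omega_{\xi_a}$. Let $\kappa_a$ be the action on $V\otimes S_G$ of the image of $\xi_a$ in $\mf k_\Delta\subset U(\mf g)\otimes C(\mf p)$. The group $\widetilde K$ acts on $V\otimes S_G$ through $\nu$ and the spin representation, with differential $\kappa_a+\omega_a$.

The operators $d,\iota_a,\omega_a$ are $U(\mf g)$-linear, so they commute with $D$ and with the $\kappa_b$. Also $[D,\kappa_a]=0$ and $[d,\omega_a]=0$. Equivariance gives
\[
[\kappa_a,\kappa_b]=f_{abc}\kappa_c,\qquad[\omega_a,\omega_b]=f_{abc}\omega_c,\qquad[\iota_a,\omega_b]=f_{abc}\iota_c.
\]
Set $A=\kappa_a\iota_a$, $B=\omega_a\iota_a$ and $C=f_{abc}\iota_a\iota_b\iota_c$, and define
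\begin{equation}\label{bigD}
d_K=d+2A+B+\tfrac16C,\qquad\mathbb D=(-1)^{\deg}D+d_K.
\end{equation}
The operator $\mathbb D$ commutes with $\widetilde K$.

\textbf{Step 2: its square.} Write $[\ ,\ ]_+$ for the anticommutator. Put $R_\kappa=f_{abc}\kappa_a\iota_b\iota_c$ and $R_\omega=f_{abc}\omega_a\iota_b\iota_c$. The relations above give
\[
A^2=\tfrac12R_\kappa,\qquad[A,B]_+=\kappa_a[\iota_a,\omega_b]\iota_b=-R_\kappa,
\]
\[
B^2=\omega_a\omega_b\iota_a\iota_b+\omega_a[\iota_a,\omega_b]\iota_b=\tfrac12R_\omega-R_\omega.
\]
Hence $(2A+B)^2=-\frac12R_\omega$. Next,
\[
[d,C]_+=f_{abc}(\omega_a\iota_b\iota_c-\iota_a\omega_b\iota_c+\iota_a\iota_b\omega_c)=3R_\omega.
\]
Indeed, moving $\omega$ to the left produces only multiples of $f_{abc}f_{abe}\iota_e\iota_c$, which vanishes by symmetry in $c,e$. The element $C$ is odd in the $\iota_a$ and is $\mf k$-invariant, so it commutes with the $\omega_a$. Therefore $C^2=[A,C]_+=[B,C]_+=0$. Altogether,
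\[
d_K^2=[d,2A+B]_+=(2\kappa_a+\omega_a)\omega_a=\sum_a(\kappa_a+\omega_a)^2-\sum_a\kappa_a^2.
\]
All terms of $d_K$ have odd degree and commute with $D$, so $d_K$ anticommutes with $(-1)^{\deg}D$. By \eqref{square},
\[
\mathbb D^2=D^2+d_K^2=\sum_a(\kappa_a+\omega_a)^2+\|\rho_c\|^2-\|\Lambda\|^2.
\]
On the $E_\gamma$-isotypic component this equals $\|\gamma+\rho_c\|^2-\|\Lambda\|^2=0$. Define
\[
\Phi(V)=\ker\mathbb D/\operatorname{im}\mathbb D\quad\text{on}\quad\Hom_{\widetilde K}(E_\gamma,V\otimes S_G).
\]
If $V$ is concentrated in degree zero, then $\mathbb D=D$. This gives (i).

\textbf{Step 3: passage to the derived category.} The shift changes the signs of $d$, $\iota_a$ and $(-1)^{\deg}$. It thus replaces $\mathbb D$ by $-\mathbb D$ and leaves $\Phi$ unchanged. For a morphism $f:V_1\to V_2$, the sequence $0\to V_2\to\mathrm{Cone}(f)\to V_1[1]\to0$ gives a periodic long exact sequence whose connecting map is $\pm\Phi(f)$.

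The components of $\mathbb D$ have degrees $1,0,-1,-3$, and the component of degree $1$ is $d$. By Lemma \ref{top}, $\Phi$ vanishes on acyclic complexes. Hence $\Phi$ inverts quasi-isomorphisms. It also kills null-homotopic maps, since they factor through the cone of an identity map. So $\Phi$ descends to the derived category and satisfies (ii).
\end{proof}

\subsection{Standard sheaves on orbits outside $Z$}

\begin{lemma}\label{off}
If $Q\cap Z=\emptyset$, then $\Phi(\mc I(Q,\tau))=0$.
\end{lemma}

\begin{proof}
Put $\mc F=\mc I(Q,\tau)$ and $V=\Gamma\mc F$. Fix one $\varepsilon$, and write $\mf b_\varepsilon=\mf h+\mf n$ and $\rho=\rho_\varepsilon$. Let $x\in F$ be the point with $\mf b_x=\mf h+\bar{\mf n}$. Then $\lambda_x=\Lambda$ and $\rho_x=-\rho$.

\textbf{Step 1:} We show that $\Lambda-\rho$ is not a $\mf t$-weight of $H_*(\bar{\mf n},V)$. Suppose that it is. By the Casselman--Osborne theorem, the generalized $\mf h$-weights of this homology have the form $w\Lambda-\rho$. If $w\Lambda|_{\mf t}=\Lambda$, comparing norms gives $w\Lambda=\Lambda$. So $\Lambda-\rho$ is a generalized $\mf h$-weight.

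Put $\Lambda'=\Lambda+2\rho$, which is dominant and regular. Let $\mc F'$ be the $\mc D_{\Lambda'}$-module obtained by twisting $\mc F$ by the anticanonical bundle, and put $V'=\Gamma\mc F'$. Let $V_{2\rho}$ be the irreducible $\mf g$-module of highest weight $2\rho$. The sheaf $\mc F'\otimes V_{2\rho}$ has a $\mf g$-stable filtration whose quotients are twists of $\mc F$ with infinitesimal characters $\Lambda+\eta$. Here $\eta$ is a sum of positive roots, and $\eta=0$ occurs once. Since $\|\Lambda+\eta\|>\|\Lambda\|$ for $\eta\ne0$, the module $V$ is a direct summand of $V'\otimes V_{2\rho}$.

Filtering $V_{2\rho}$ by $\mf b_x$-submodules, we find $w$ such that $w\Lambda'-\rho$ occurs in $H_*(\bar{\mf n},V')$ and $\Lambda-w\Lambda'$ is a weight of $V_{2\rho}$. Then $\|\Lambda-w\Lambda'\|\le\|2\rho\|=\|\Lambda-\Lambda'\|$, that is,
\[
\langle\Lambda-w^{-1}\Lambda,\Lambda'\rangle\le0.
\]
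But $\Lambda-w^{-1}\Lambda$ is a non-negative combination of positive roots, so it is zero. Thus $w\in W(\mf l,\mf h)\cong(\bZ/2\bZ)^r$, and all points in relative position $w=w^{-1}$ to $x$ lie in $F$.

The sheaf $\mc F'$ is a direct image from $Q$, and $Q\cap F=\emptyset$. By base change, the derived fibre of $LI_w\mc F'$ at $x$ is zero. This contradicts Theorem \ref{BB}(b).

\textbf{Step 2:} For a reductive subalgebra $\mf r$ on which the form is nondegenerate, let $D(\mf g,\mf r)$ be Kostant's cubic Dirac operator \cite{Ko}. By \cite[Section 3]{HPR},
\[
D(\mf g,\mf t)=D(\mf g,\mf h)+D_\Delta(\mf h,\mf t)=D+D_\Delta(\mf k,\mf t),
\]
where the subscript $\Delta$ indicates the diagonal embedding. This operator acts on $V\otimes S'$, where $S'$ is a spin module for $\mf t^\perp\subset\mf g$. By Kostant's analogue of \eqref{square}, its square is zero on the $\mf t$-weight space $(V\otimes S')_\Lambda$.

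First write $S'=\bigwedge\bar{\mf n}\otimes\bC_\rho\otimes S_{\mf a}$, with $S_{\mf a}$ a spin module for $\mf a$. Place $\bigwedge^p\bar{\mf n}$ in degree $-p$. By \cite[Section 2]{HPR}, $D(\mf g,\mf h)$ has components of degrees $\pm1$, and the one of degree $1$ is a non-zero multiple of the $\bar{\mf n}$-homology differential. The operator $D_\Delta(\mf h,\mf t)$ has degree $0$. By Step 1 and Lemma \ref{top}, $D(\mf g,\mf t)$ is exact on $(V\otimes S')_\Lambda$.

Now write $S'=S_G\otimes S''$, with $S''$ the spin module for $\mf k\cap\mf t^\perp$. The decomposition
\[
V\otimes S'=\bigoplus_\mu\Hom_{\mf k}(E_\mu,V\otimes S_G)\otimes(E_\mu\otimes S'')
\]
is stable under both $D$ and $D_\Delta(\mf k,\mf t)$. The space $(E_\gamma\otimes S'')_\Lambda$ is the line spanned by the product of the highest weight vectors. The odd operator $D(\mf k,\mf t)$ preserves this line and therefore kills it. So $\Hom_{\mf k}(E_\gamma,V\otimes S_G)$, with the differential $\pm D$, is a direct summand of $(V\otimes S')_\Lambda$. Hence it is exact.
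\end{proof}

\subsection{Irreducible sheaves supported in $Z$}

\begin{lemma}\label{on}
Let $\mc N$ be an irreducible $(\mc D_\Lambda,K_\bC)$-module supported in $Z$. Then $\dim\Phi(\mc N)=2^{[l_0/2]}$ if $\mc N$ is one of the $\mc N_\varepsilon$, and $\Phi(\mc N)=0$ otherwise.
\end{lemma}

\begin{proof}
By Kashiwara's theorem and the isomorphism $Z\cong K_\bC\times_{\bar B_K}F$, the module $\mc N$ corresponds to an irreducible $T_\bC$-equivariant twisted $\mc D$-module $\mc N_F$ on the flag variety $F$ of $\mf l$. Its infinitesimal character is $\Lambda-\rho(\mf u)$, which is orthogonal to every $\beta_i$. By Theorem \ref{BB}(a) for $\mf l$, the $(\mf l,T)$-module $V_F=\Gamma(F,\mc N_F)$ is irreducible or zero.

The normal bundle of $Z$ is induced from the $\bar B_K$-module $\mf g/(\mf k+\bar{\mf q})$, which is $\mf u\cap\mf p$ as a $T$-module. Filter $\mc N$ by normal order. The sections of the associated graded sheaf form the $K_\bC$-module induced from a $\bar B_K$-module whose restriction to $T$ is
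\[
R=V_F\otimes\bC_{2\rho(\mf u\cap\mf p)}\otimes\mathrm{Sym}(\mf u\cap\mf p).
\]
The highest weight vector generates $E_\tau$ over $\bar B_K$, so Frobenius reciprocity gives $[\Gamma\mc N:E_\tau]\le\dim R_\tau$. Also $[E_\tau\otimes S_G:E_\gamma]\le\dim(S_G)_{\gamma-\tau}$. Thus
\[
[\Gamma\mc N\otimes S_G:E_\gamma]\le\dim(R\otimes S_G)_\gamma.
\]

The character of $S_G$ is
\[
2^{[l_0/2]}\,e^{-\rho(\mf u\cap\mf p)}\prod_{\alpha\in\Delta(\mf u\cap\mf p)}(1+e^\alpha)\prod_{i=1}^r(e^{\beta_i/2}+e^{-\beta_i/2}),
\]
and $\gamma=\Lambda-\rho(\mf u)+\rho(\mf u\cap\mf p)$. The weights of $V_F$ lie in $\Lambda-\rho(\mf u)+\sum\bR\beta_i$. Pairing with $\Lambda$ shows that no weight of $\mf u\cap\mf p$ can be used in forming the weight $\gamma$. Hence
\[
\dim(R\otimes S_G)_\gamma=2^{[l_0/2]}\sum_\varepsilon\dim(V_F)_{\Lambda-\rho(\mf u)+\frac12\sum\varepsilon_i\beta_i}.
\]

An irreducible weight module of $\mf{sl}_2$ with infinitesimal character zero which contains the weight $\pm1$ is the limit of discrete series with weights $\pm1,\pm3,\dots$ (with one choice of sign throughout). So if the term indexed by $\varepsilon$ is non-zero, then $V_F$ is the module of sections of the delta sheaf at $\bar{\mf b}_\varepsilon$, and $\mc N=\mc N_\varepsilon$. In that case this term is $1$ and the others vanish. This proves the vanishing statement, and also the bound $[\delta_\varepsilon\otimes S_G:E_\gamma]\le2^{[l_0/2]}$.

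The bound is attained, since $E_\gamma\subset E_{\gamma+\rho_\varepsilon-\rho_c}\otimes E_{\rho_\varepsilon-\rho_c}^*$ and $S_G$ contains $2^{[l_0/2]}$ copies of the second factor. Finally $\delta_\varepsilon$ is unitary, so $D$ vanishes on the $E_\gamma$-isotypic component.
\end{proof}

\subsection{Purity along $Z$}

\begin{lemma}\label{pure}
Let $\mc M$ be an irreducible $(\mc D_\Lambda,K_\bC)$-module, and let $i:Z\to\mc B$ be the inclusion. Then $i_*i^!\mc M$ is isomorphic in $\mathbf D_\Lambda$ to a direct sum of shifts of irreducible modules.
\end{lemma}

\begin{proof}
\textbf{Step 1: removing the twist.} By Theorem \ref{BL}, we may work in the geometric equivariant derived category. The weight $\Lambda-\rho_\varepsilon$ is a weight of $T$ and vanishes on $\mf a$. So some multiple $N(\Lambda-\rho_\varepsilon)$, $N>0$, defines a $(\mf g,K_\bC)$-equivariant line bundle $\mc L$ on $\mc B$, and $\mc D_\Lambda$ is the sheaf of differential operators on $\mc L^{1/N}$.

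Let $Y$ be the complement of the zero section of $\mc L$. Let $K_1=K_\bC\times\bC^\times$ act on $Y$, with $z\in\bC^\times$ acting by $z^N$. Our category is the direct summand of the untwisted category $D^b_{K_1}(Y)$ on which the $N$-th roots of unity act by a fixed faithful character.

The group $K_1$ has finitely many orbits on $Y$, so the Riemann--Hilbert correspondence applies. It turns $\mc M$ into the intersection complex of an equivariant local system on an orbit, and such a local system has finite monodromy. As in \cite[Section 6]{BBD}, we may therefore work over a finite field, with $\mc M$ equivariant and pure of weight $0$. Let $Y_F\subset Y_Z$ be the preimages of $F\subset Z$ in $Y$, with inclusions $i_F$ and $i_Z$ into $Y$.

\textbf{Step 2: contraction.} With $U=\exp\mf u$, the action map $U\times Y_F\to Y$ is an open embedding. Choose a cocharacter of $T_\bC$ which centralizes $\mf l$ and has positive weights on $\mf u$. It fixes $F$ pointwise and acts on $\mc L|_F$ by a single character. Take its $N$-th power and correct it by a cocharacter of the factor $\bC^\times$. We obtain a cocharacter of $K_1$ which fixes $Y_F$ pointwise and contracts $U\times Y_F$ onto $Y_F$.

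Let $p:U\times Y_F\to Y_F$ be the projection. The contraction lemma for $\bC^\times$-equivariant complexes (see \cite{Br}) gives
\[
i_F^!\mc M\cong p_!(\mc M|_{U\times Y_F}).
\]
The left side has weights $\ge0$ and the right side has weights $\le0$ \cite[5.1.14]{BBD}. So $i_F^!\mc M$ is pure.

\textbf{Step 3: decomposition.} The action map $a:K_\bC\times Y_F\to Y_Z$ is smooth and surjective. By equivariance, $a^!i_Z^!\mc M\cong\mathrm{pr}_2^!\,i_F^!\mc M$. Hence $i_Z^!\mc M$ is pure. So are the complexes it defines on the finite-dimensional approximations to the Borel construction of $Y_Z$.

Over the algebraic closure, a pure complex is a direct sum of shifted simple perverse sheaves \cite[5.3.8, 5.4.5]{BBD}. Taking a sufficiently acyclic approximation gives such a decomposition of $i_Z^!\mc M$ in $D^b_{K_1}(Y_Z)$, as in \cite[Section 5]{BL1}.
\end{proof}

This completes the proof of Theorem \ref{main}.

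\section{Uniqueness and multiplicity one in the $\tGL(n,\bR)$ case}\label{unique}

\subsection{Unitary induction}
Let $G$ be connected, as before. Let $LN$ be a real parabolic subgroup whose Levi factor $L$ is $\theta$-stable and has $\mf h$ in its complexified Lie algebra. Let $G'$ be the identity component of $L$, and use primes for the objects attached to $G'$. The groups $G$ and $G'$ have the same $T$ and the same $l_0$.

\begin{proposition}\label{induction}
Let $\sigma$ be an irreducible unitary representation of $G'$ with real infinitesimal character, and let $\pi=\Ind_{G'N}^G\sigma$. Then
\[
H_D(\pi)\cong\bigoplus_\mu\,[H_D(\sigma):E'_\mu]\ E_{\{\mu+\rho_c'\}-\rho_c},
\]
where the sum is over those $\mu$ for which $\mu+\rho'_c$ is regular for $\mf k$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the infinitesimal character of $\sigma$, which is also that of $\pi$. Let $\mf s$ be the orthogonal complement of $\mf k'$ in $\mf k$. It has even dimension. The map $Y+\theta Y\mapsto Y-\theta Y$, for $Y\in\mathrm{Lie}(N)$, identifies $\mf s$ with the complement of $\mf p'$ in $\mf p$. This map is $K'$-equivariant and preserves the form up to sign. Hence $S_G\cong S_{G'}\otimes S_{\mf s}$ as $\mf k'$-modules. In particular, the weights $\{\mu+\rho_c'\}-\rho_c$ that occur in the statement are relevant.

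Let $\gamma$ be relevant with $\|\gamma+\rho_c\|=\|\Lambda\|$. No other $E_\gamma$ occurs on either side. Since $\pi|_K=\Ind_{K'}^K\sigma$, Frobenius reciprocity gives
\begin{equation}\label{frob}
\Hom_{\mf k}(E_\gamma,H_D(\pi))=\Hom_{\mf k}(E_\gamma,\pi\otimes S_G)\cong\Hom_{\mf k'}(E_\gamma\otimes S_{\mf s},\ \sigma\otimes S_{G'}).
\end{equation}

The $\mf t$-modules $E_\gamma\otimes S_{\mf s}\otimes E'_{\rho'_c}$ and $E_\gamma\otimes E_{\rho_c}$ have the same character. Their longest weights are the $W(\mf k,\mf t)$-conjugates of $\gamma+\rho_c$, each occurring once. Likewise, the longest weights of $E'_\mu\otimes E'_{\rho_c'}$ are the $W(\mf k',\mf t)$-conjugates of $\mu+\rho_c'$, each occurring once. So every $E'_\mu\subset E_\gamma\otimes S_{\mf s}$ satisfies $\|\mu+\rho_c'\|\le\|\Lambda\|$. The constituents giving equality are exactly those with $\{\mu+\rho_c'\}=\gamma+\rho_c$, and each of these occurs once.

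By the Dirac inequality, every $E'_\mu\subset\sigma\otimes S_{G'}$ satisfies $\|\mu+\rho_c'\|\ge\|\Lambda\|$, with equality exactly on $H_D(\sigma)$. Therefore the dimension of \eqref{frob} is the sum of $[H_D(\sigma):E'_\mu]$ over all $\mu$ with $\{\mu+\rho_c'\}=\gamma+\rho_c$.
\end{proof}

\subsection{A single chain}

\begin{lemma}\label{block}
For all $k\ge1$ and $c\in\{\frac12,\frac32,\dots\}$, we have $e(\sigma(k,c))=1$.
\end{lemma}

\begin{proof}
Let $\Lambda$ list the absolute values of the entries of $\mc A(k,c)$ in decreasing order. If $c>k$, this is the chain itself. If $c<k$, it consists of the $c-\frac12$ entries $c+k-2,c+k-4,\dots,k-c+1$, followed by $k-c,k-c-1,\dots,\frac12$. In both cases
\[
\Lambda-\rho_c=(g_1,\dots,g_k),\qquad g_j=\max\{c-j,\tfrac12\}.
\]
By \eqref{e} and Theorem \ref{HP}, we must count the ways in which $\tau-\rho_n$ or $\tau-\overline{\rho_n}$, with $\tau$ as in \eqref{ktypes}, is a signed permutation of $(g_1,\dots,g_k)$.

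The last coordinate of $\tau-\overline{\rho_n}$ is at least $c+1>g_1$, so $\overline{\rho_n}$ contributes nothing. The coordinates of $\tau-\rho_n$, read from the right, are $u_j=c-j+2\mu_j$.

For $j<c$, induction on $j$ shows that $c-j$ is the largest entry of $(g_1,\dots,g_k)$ not yet used. Since $u_j\ge c-j$, this forces $\mu_j=0$. For $j>c$ we then need $u_j=\pm\frac12$. The only integer solution is
\[
\mu_j=\big\lceil\tfrac12(j-c-\tfrac12)\big\rceil.
\]
The resulting sequence $(\mu_j)$ is non-negative and non-decreasing. So there is exactly one such $\tau$, and it has multiplicity one.
\end{proof}

\subsection{Proof of Theorem \ref{cover}}

\begin{proof}
\textbf{Step 1:} Suppose $H_D(\pi)\neq0$. We show that $\pi$ is attached to chains. By Theorem \ref{HP} and the formulas in Subsection \ref{dual}, its infinitesimal character is $(a_1,\dots,a_m)$ with $a_i\in\frac12+\bZ$. So its standard coordinates lie in $\frac14+\frac12\bZ$, apart from a single $0$ when $n$ is odd.

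Write $\pi$ as in Theorem \ref{Huang}. The infinitesimal character is real, so no twist $|\det|^{iy}$ with $y\ne0$ occurs. Suppose a complementary series occurs. Increasing its parameter $s$ slightly preserves unitarity and the $K$-types, and strictly increases the norm of the infinitesimal character. This violates the Dirac inequality, which is already an equality for $\pi$.

Finally, for odd $k$ the infinitesimal character of $T_k$ has all its standard coordinates in $\frac12\bZ$. So the only possible factor of odd size is a single $T_1$. All other factors come from the $\sigma(k,c)$, and $\pi$ is attached to chains.

\textbf{Step 2:} Let $\pi$ be attached to the chains $\mc A(k_i,c_i)$. Let $G'$ be the identity component of $L$, and put
\[
\sigma=\boxtimes_i\,\sigma(k_i,c_i),\qquad\pi^+=\Ind_{G'N}^{G_n}\sigma.
\]
The Dirac inequality holds for each factor of $\sigma$. So \eqref{e} and Lemma \ref{block} give $e(\sigma)=\prod_ie(\sigma(k_i,c_i))=1$, that is, $H_D(\sigma)=2^{[l_0/2]}E'_\mu$ for one $\mu$. By Theorem \ref{HP}, the coordinates of $\mu+\rho_c'$ are the entries of the chains, up to order and signs.

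None of these entries is zero. So $\mu+\rho_c'$ is regular for $\mf{so}(n)$ exactly when their absolute values are distinct. By Proposition \ref{induction}, $H_D(\pi^+)=0$ if they are not distinct. If they are distinct, then $e(\pi^+)=1$, and $H_D(\pi^+)$ consists of $2^{[l_0/2]}$ copies of $E_{\Lambda-\rho_c}$ or, for even $n$, possibly of $E_{\overline\Lambda-\rho_c}$. Here $l_0=n-m$.

\textbf{Step 3:} We pass from $\pi^+$ to $\pi$. By \eqref{ktypes}, an element of determinant $-1$ in the $i$-th block carries $\sigma(k_i,c_i)$ to a non-isomorphic module.

\textbf{Case:} $n$ is even. The stabilizer of $\sigma$ in $L$ is $G'$. By Clifford theory the inducing representation of $L$ is $\Ind_{G'}^L\sigma$, so $\pi=\Ind_{G_n}^{\tGL(n,\bR)}\pi^+$. Thus $\pi|_{G_n}$ is the sum of $\pi^+$ and its outer conjugate, which gives the formula for $H_D(\pi)$.

A genuine $\mathrm{Pin}(n)$-type restricts to $E_\tau\oplus E_{\bar\tau}$ with $\tau\ne\bar\tau$, and the two summands have the same spin norm. Its multiplicity in $\pi$ is $[\pi^+:E_\tau]+[\pi^+:E_{\bar\tau}]$. So when $e(\pi^+)=1$, exactly one $\mathrm{Pin}(n)$-type of $\pi$ has spin norm $\|\Lambda\|$, and it occurs once.

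\textbf{Case:} $n$ is odd. A lift $z$ of $-I_n$ is central, and $\tGL(n,\bR)=G_n\langle z\rangle$. The stabilizer of $\sigma$ in $L$ is $G'\langle z\rangle$. So $\pi$ is induced from an extension of $\sigma$ to $G'\langle z\rangle N$, and $\pi|_{G_n}=\pi^+$. Since $z$ acts by a scalar, the $\mathrm{Pin}(n)$-types of $\pi$ correspond bijectively, with their multiplicities, to the $\mathrm{Spin}(n)$-types of $\pi^+$. All assertions now follow from Step 2 and \eqref{e}.
\end{proof}

\end{document}
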